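\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\Aug}{Aug}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title{Augmentations, Rulings, and Clusters}
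\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a cluster structure for every irreducible component of the augmentation variety of every Legendrian link in $\mathbb{R}^3$. The initial seed consists of cycles on the surface of a normal ruling, and the cluster charts do not depend on the front. When the augmentation variety is smooth, the upper cluster algebra is its ring of regular functions constant along the kernel of a natural 2-form. In particular, every positive link has a Legendrian representative whose augmentation variety is a cluster $\mathrm{K}_2$ variety with an explicit quiver. Every decomposable graded filling of any Legendrian link gives a cluster chart.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gao, Shen and Weng \cite{GSW} asked whether the augmentations of the Chekanov--Eliashberg dga carry a cluster structure, and they found one for the rainbow closure of a positive braid. In this paper we construct one for every Legendrian link in the standard contact $\mathbb{R}^3$. The link need not be a braid closure or admit a filling, and its augmentation variety may be singular or reducible.

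\subsection{Context}
Cluster structures on moduli of augmentations or sheaves have been obtained one family at a time. Besides rainbow closures, the families include alternating strand diagrams \cite{STWZ}, grid plabic graphs \cite{CW}, $(-1)$-closures of positive braids \cite{CGGLSS,GLSBS}, and 2-bridge links \cite{CHW}. Each construction starts from a combinatorial model special to its family.

For a general link, Henry and Rutherford \cite{HR} decomposed the augmentation variety into strata indexed by normal rulings. For braid varieties these strata agree with the weave and Deodhar strata \cite{ACHLLW}. Casals \cite[\S2.5]{Cas} expects rulings to give some form of cluster structure in general. Capovilla-Searle and Pan \cite[\S1.5]{CP} suggest that the ruling polynomial should constrain its quiver.

Our construction has two steps. We first define a regular 2-form on every augmentation variety and show that it restricts to the intersection form of the ruling surface on each stratum. We then show that this form forces a seed: its mutation directions are the divisorial valuations along which the form stays nondegenerate. The formula for the form adapts those of Mellit \cite{Mel} and Casals--Gorsky--Gorsky--Simental \cite{CGGS} from invertible matrices to complexes; see \cite{ST} for a categorical source of such forms. Reading a seed from divisors is an idea of Gross--Hacking--Keel \cite{GHK}, and it appears for braid varieties in \cite{GLSBS}.

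\subsection{Cluster Structures on Augmentation Varieties}
Let $\Lambda$ be a Legendrian link with a front $D$, a Maslov potential in $\Z/m$ with $m\ge0$ even, and one marked point on each component. As in \cite{GSW}, the augmentation variety is the affine scheme of all augmentations. We work over $\C$.

A normal ruling $\rho$ has an oriented surface $\Sigma_\rho$ with boundary $\Lambda$. Its stratum is the product of a torus $T_\rho$ and an affine space, whose coordinates correspond to the returns of $\rho$. Each irreducible component $Z$ of the augmentation variety has a unique dense stratum. We write
\[
K(Z)=\C(T_\rho)\subset\C(Z)
\]
for the function field of its torus. This is the field of functions constant along the kernel of our 2-form. The affine directions have to be discarded, because a Reidemeister move can multiply $Z$ by $\A^1$. Seeds and upper cluster algebras are recalled in Appendix \ref{app}.

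\begin{thm}[Proposition \ref{finite} and Theorems \ref{laurent}, \ref{invariance}, \ref{smooth}]\label{main}
Let $Z$ be any irreducible component of the augmentation variety of any Legendrian link, and let $\rho$ be its dense ruling. There is a canonical seed $\s(Z)$ on $T_\rho$. Its vertices are classes in $H_1(\Sigma_\rho)$ and its quiver records their intersection numbers. Let $\cU(Z)\subset K(Z)$ be its upper cluster algebra.
\begin{enumerate}
\item The set of cluster charts of $\s(Z)$ is invariant under Legendrian isotopy.
\item We have $\cO(Z)\cap K(Z)\subset\cU(Z)$. That is, these functions are Laurent polynomials in every cluster chart.
\item If the augmentation scheme is smooth along $Z$, then $\cO(Z)\cap K(Z)=\cU(Z)$.
\item If in addition $\rho$ has no returns, then $Z=\Spec\cU(Z)$. The cluster charts are open in $Z$ and cover it up to codimension two. The number of vertices of the quiver is the number of rulings whose strata have codimension one in $Z$.
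\end{enumerate}
\end{thm}

\begin{rmk}
For a singular component we prove only the inclusion (2). The cluster variety is then a canonical birational model of $Z$ modulo its affine directions.
\end{rmk}

\subsection{Positive Links}
Call a front \emph{positive} if it has a $\Z/2$-graded normal ruling $\rho_0$ in which every crossing is a switch. Every positive link has a Legendrian representative with a positive front \cite[Lemma 3.1]{HS}. The eyes of $\rho_0$ are the Seifert circles. Suppose two crossings join the same two eyes and are consecutive among the crossings that do so. The loop in $\Sigma_{\rho_0}$ through their two bands is called a \emph{Hopf cycle}.

\begin{thm}[Theorem \ref{positive}]\label{mainpos}
The $\Z/2$-graded augmentation variety of a positive front is a cluster $\mathrm{K}_2$ variety of full rank. The unfrozen part of its quiver is the intersection quiver of the Hopf cycles.
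\end{thm}

For the rainbow closure of a positive braid, the Hopf cycles surround the bricks of the braid, as in \cite{GSW}. Theorem \ref{mainpos} also covers positive links that are not fibered, such as $5_2$ and $7_4$.

\subsection{From Fillings to Cluster Charts}
An exact Lagrangian cobordism is \emph{decomposable} if it is built from Legendrian isotopies, births of unknots and saddles \cite{EHK}. We require the Maslov potential to extend over it. For $m=2$ this only asks that it be oriented. We describe its map on augmentations by the Morse complex formulas of Section \ref{fillings}.

\begin{thm}[Theorem \ref{cobordism}]\label{mainfill}
A decomposable cobordism from $\Lambda_-$ to $\Lambda_+$ sends each component $Z_-$ to a component $Z_+$. It sends cluster charts to cluster charts, after multiplying by a fixed torus. In particular, every decomposable filling of any Legendrian link determines a cluster chart.
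\end{thm}

This extends the theorem of \cite{GSW} on admissible fillings of positive braids. We do not treat non-decomposable fillings. We also do not claim that every cluster chart comes from a filling.

\section{Augmentation Varieties and Normal Rulings}

This section fixes conventions and gives the versions of known results \cite{Hen,HR,Su} that we need. Its last part follows the dense strata through the moves of a front.

\subsection{Morse Complex Sequences}
Let $D$ be a generic front with Maslov potential $\mu$. Each component has at least one marked point, and exactly one unless we say otherwise. Crossings, cusps and marked points are called \emph{events}. They have distinct $x$-coordinates and cut the plane into \emph{slices}. A crossing has \emph{degree zero} if its strands have the same potential. Strands of even potential are oriented to the right.

Let $R$ be a commutative $\C$-algebra. A \emph{complex} on a slice is a free $R$-module with a basis $e=(e_1,\dots,e_p)$, indexed by the strands from top to bottom and graded by $\mu$. Its differential $\partial$ has degree $-1$, and the coefficient $[\partial e_i:e_j]$ vanishes unless $j>i$.

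Bases are row vectors, and matrices act on the right. Let $B$ be the group of degree-preserving lower triangular matrices, and let $U\subset B$ be its unipotent subgroup. Two complexes are \emph{$U$-equivalent} if they differ by a change of basis in $U$. On two adjacent strands we use the blocks
\[
x(r)=\begin{pmatrix}1&0\\ r&1\end{pmatrix},\qquad
y(r)=\begin{pmatrix}1&r\\ 0&1\end{pmatrix},\qquad
w=\begin{pmatrix}0&1\\ 1&0\end{pmatrix}.
\]

Let $P_\lambda$ be the complex with two generators $a,a'$ and $\partial a=\lambda a'$. Suppose that $\lambda=[\partial e_i:e_{i+1}]$ is a unit in a complex $C$. The \emph{reduction} $\overline C$ is the quotient of $C$ by $e_i$ and $\partial e_i$, with the other $e_j$ as its basis. The vectors $e_j-\lambda^{-1}[\partial e_j:e_{i+1}]e_i$ for $j\ne i,i+1$ span a complementary subcomplex. Thus an explicit \emph{splitting matrix} in $U$ gives
\begin{equation}\label{split}
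C\cong\overline C\oplus P_\lambda .
\end{equation}

\begin{defn}
An \emph{augmentation} of $D$ over $R$ assigns $b\in R$ to each crossing of degree zero and $t\in R^\times$ to each marked point. At the other crossings we put $b=0$. Starting from the zero complex, we require that the following rules can be carried out from left to right.
\begin{itemize}
\item At a left cusp, add the summand $P_1$.
\item At a crossing of strands $i,i+1$, require $[\partial e_i:e_{i+1}]=0$ and change the basis by $x(b)w$.
\item At a marked point on strand $i$, replace $e_i$ by $te_i$.
\item At a right cusp of strands $i,i+1$, require $[\partial e_i:e_{i+1}]=-1$ and pass to the reduction.
\end{itemize}
These equations define the affine scheme $\Aug(D)$.
\end{defn}

These are the Morse complex sequences in A-form. For plat fronts they are the augmentations of the Chekanov--Eliashberg dga, up to conventions for signs and for $t^{\pm1}$ \cite[\S5]{HR}. We use nothing else about the dga. By \eqref{split}, all complexes in such a sequence are contractible.

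\begin{lem}\label{push}
A $U$-equivalence between two complexes induces a $U$-equivalence between their reductions. It also induces a bijection between their continuations to the right, natural in $R$. Corresponding continuations have the same values $t$ and $U$-equivalent complexes on every slice.
\end{lem}
\begin{proof}
The coefficients $[\partial e_i:e_{i+1}]$ are invariant under $U$. To compare reductions, include the first one in $C$ by \eqref{split} and project to the second. This chain map is unitriangular. It remains to carry $u\in U$ through the other events. At a crossing we have $ux(b)w=x(b+u_{i+1,i})wu'$ with $u'\in U$. At a marked point we conjugate $u$ by a diagonal matrix. At a left cusp we take $u\oplus1$.
\end{proof}

\subsection{Ruling Strata}
A basis $f=eu^{-1}$ with $u\in U$ is \emph{normal} if the strands split into pairs $(a,a')$ with $\partial f_a=\lambda f_{a'}$ and $\lambda$ a unit. Over a field, an acyclic complex has a normal basis. Its pairing is unique, being determined by ranks of submatrices \cite{Bar}. Two pairs are \emph{interlaced} if their strands alternate in height.

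\begin{lem}\label{slide}
Let $f$ be normal, and let $i,i+1$ be strands of equal potential. If their pairs are interlaced, then $x(r)p$ commutes with $\partial$ for some $p\in U$ that involves only the partners of $i$ and $i+1$. If they are not interlaced, the same holds for $y(r)$.
\end{lem}
\begin{proof}
Consider the substitution $f_\alpha\mapsto f_\alpha+rf_\beta$. It is a chain map if $\alpha$ is the upper strand of its pair and $\beta$ is the lower strand of its pair. If both are upper or both are lower, it becomes a chain map when we also add a multiple of the partner of $\beta$ to the partner of $\alpha$. This correction lies in $U$ when the partner of $\beta$ is the lower one. For $(\alpha,\beta)=(i,i+1)$ these cases are the three interlaced configurations. For $(\alpha,\beta)=(i+1,i)$ they are the disjoint configuration and the two nested ones.
\end{proof}

A \emph{normal ruling} $\rho$ is a pairing on every slice with the following properties. The two branches of a cusp are paired, and the two strands of a crossing are not. The pairing follows the strands except at certain crossings, the \emph{switches}, where it keeps the same positions. A switch has degree zero, and its two pairs are not interlaced. Any other crossing of degree zero is a \emph{return} if its pairs are interlaced on its left, and a \emph{departure} otherwise.

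Resolving the switches gives \emph{eyes}, each with an upper and a lower path. The oriented surface $\Sigma_\rho$ has a disk for each eye and a band for each switch. Its boundary is $\Lambda$.

A \emph{contact} is a point where a path meets a switch or a marked point. Give each switch a parameter $r\in\C^\times$. Its higher contact has \emph{weight} $-r^{-1}$ and its lower contact has weight $r$. A marked point has weight $t$. Let $T_\rho$ be the set of parameters $(r,t)$ such that, for every eye,
\begin{equation}\label{eye}
\prod_{\text{upper path}}(\text{weights})=-\prod_{\text{lower path}}(\text{weights}).
\end{equation}

For a contact $\alpha$ of weight $z_\alpha$, put $\sigma_\alpha=(-1)^{\mu}$ and $j_\alpha=\sigma_\alpha\dlog z_\alpha$. The $j_\alpha$ sum to zero on each eye, and they are opposite at the two ends of each band. So \eqref{eye} describes a translate of the group of $\C^\times$-valued flows on the graph of eyes and bands, where flow may enter or leave at marked points. Every component of this graph has a marked point. Solving along a spanning forest shows that $T_\rho$ is a torus, once we choose a base point. Its cocharacter lattice is
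\[
N_\rho=H_1(\Sigma_\rho,\{\text{marked points}\}).
\]

\begin{prop}\label{strata}
The pairings of a point of $\Aug(D)$ form a normal ruling. The locus $S_\rho$ with ruling $\rho$ is isomorphic to $T_\rho\times\A^{\#\mathrm{returns}}$.
\end{prop}
\begin{proof}
We scan from left to right, carrying a normal basis $f=eu^{-1}$ that depends regularly on the parameters chosen so far. We also carry the diagonal matrix $\tau$ whose entry on a path is the product of the weights passed. The basis $f\tau^{-1}$ will have all coefficients equal to $1$.

The condition at a crossing says that its strands are not paired. The new basis is $f\,x(r)wu'$ with $r=b+u_{i+1,i}$ and $u'\in U$. If the degree is nonzero, then $r=0$ and $fw$ is normal. In degree zero there are three cases.
\begin{itemize}
\item The pairs are interlaced. Then $f\,x(r)pw$ is normal by Lemma \ref{slide}, with the same coefficients. This is a return, and $r\in\A^1$ is free.
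\item The pairs are not interlaced and $r=0$. Then $fw$ is normal. This is a departure.
\item The pairs are not interlaced and $r\neq0$. We have
\begin{equation}\label{gauss}
x(r)w=y(r^{-1})\diag(-r^{-1},r)\,x(r^{-1}).
\end{equation}
By Lemma \ref{slide}, $f\,y(r^{-1})p\diag(-r^{-1},r)$ is normal. This is a switch with the stated weights.
\end{itemize}
Left cusps and marked points are immediate. At a right cusp the branches must be paired with coefficient $-1$, which is \eqref{eye}. Lemma \ref{push} then gives a normal basis of the reduction. Finally, the change of variables from the $b$'s to the $r$'s is triangular.
\end{proof}

The characters of $T_\rho$ are the units on $S_\rho$, up to scalars. Hence the map $S_\rho\to T_\rho$ depends only on the variety $S_\rho$.

\subsection{Moves of the Front}
A generic Legendrian isotopy is a sequence of \emph{moves} \cite{Swi}. A move is a Reidemeister move, an exchange of the $x$-coordinates of two events, or the passage of a marked point through a crossing or cusp. We call the vertical strip containing a move its \emph{window}.

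\begin{prop}\label{moves}
If $D$ and $D'$ differ by a move, there is an isomorphism of schemes
\[
\Aug(D)\times\A^a\cong\Aug(D')\times\A^{a'}
\]
that preserves the pairings outside the window.
\end{prop}
\begin{proof}
By Lemma \ref{push}, it suffices to fix the incoming complex and to match the outgoing complexes up to $U$-equivalence.

\emph{Exchanges and marked points.} Two exchanged events act on different generators. Their operations commute, and neither changes the condition imposed by the other. Passing a marked point through a crossing rescales $b$ by $t^{\pm1}$. Passing it through a cusp replaces $t$ by $t^{-1}$.

\emph{Reidemeister I.} The equation at the new right cusp forces $b=\pm1$ at the new crossing. The reduction is then the original complex.

\emph{Reidemeister II.} A strand $p$ crosses the two branches $a,a'$ of a cusp, with parameters $b_1,b_2$ in this order. The coefficient $\lambda=[\partial a:a']$ is the same before and after, and it equals $\pm1$. The two crossings impose the following conditions:
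\[
\begin{array}{lll}
p\text{ moves down:}&[\partial p:a]=0,&[\partial p:a']+b_1\lambda=0;\\[2pt]
p\text{ moves up:}&[\partial a':p]=0,&[\partial a:p]-b_1\lambda=0.
\end{array}
\]
The first condition follows from $\partial^2=0$. The second determines $b_1$ if that crossing has degree zero, and is vacuous otherwise. The parameter $b_2$ is free if its crossing has degree zero. Apart from the position of $p$, the basis changes by an element of $U$. So the reductions at $(a,a')$ before and after are $U$-equivalent. This settles the case of a right cusp. For a left cusp we also use \eqref{split}.

\emph{Reidemeister III.} On each side, the three conditions say that $\partial$ vanishes on the subquotient spanned by the three strands. With parameters $(q_1,q_2,q_3)$ for the word $s_1s_2s_1$, the change of basis is
\begin{equation}\label{R3}
g=\begin{pmatrix}0&0&1\\0&1&q_1\\1&q_3&q_2\end{pmatrix}.
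\end{equation}
The word $s_2s_1s_2$ with parameters $(q_3,\,q_2-q_1q_3,\,q_1)$ gives the same matrix.
\end{proof}

Two marked points on one component can be slid together, and then only their product matters. Thus each extra marked point multiplies $\Aug(D)$ and all its strata by $\Gm$.

\begin{prop}\label{flip}
In Proposition \ref{moves}, let $Z,Z'$ be corresponding components with dense rulings $\rho,\rho'$. Then $K(Z)=K(Z')$. Either $T_\rho=T_{\rho'}$, or
\[
T_\rho=(\Gm)_q\times T^\circ,\qquad T_{\rho'}=(\Gm)_{q'}\times T^\circ,\qquad qq'=\chi_1-\chi_2,
\]
where $\chi_1\neq\chi_2$ are units on a torus $T^\circ$.
\end{prop}
\begin{proof}
Let $S$ be the locus with the same pairings as $\rho$ outside the window. If these pairings determine the ruling inside the window for both fronts, then $S_\rho=S=S_{\rho'}$ up to affine factors, and the tori agree. This happens whenever each window has at most one crossing of degree zero. Two moves remain: the exchange of two crossings of degree zero, and Reidemeister III on three strands of equal potential.

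Across such a window, the pairing is conjugated by the product of the transpositions at the non-switches.
\begin{itemize}
\item For an exchange, two different sets of switches can give the same result only if the strands of one crossing are paired with those of the other. If these two pairs are interlaced, the first crossing is a return, and the second is determined by the outgoing pairing. If they are nested, a departure must be followed by a return. The only ambiguity is (switch, switch) against (departure, return).
\item For Reidemeister III, the group $S_3$ acts freely on pairings, so the two subwords of $s_1s_2s_1$ have the same product. The sequence (departure, switch, switch) is impossible, since the last two pairs would be interlaced. The only ambiguity is (switch, switch, switch) against (departure, switch, return).
\end{itemize}
In both ambiguous cases the ruling with only switches in the window exists for both fronts. We compute in a normal basis $f$ at the left end of the window.

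For the exchange, write $\partial f_i=\lambda_1f_{j+1}$ and $\partial f_{i+1}=\lambda_2f_j$. Let $q,q'$ be the parameters of the two crossings. The outgoing pairs are nested exactly when $\Delta=\lambda_1-\lambda_2qq'$ is nonzero. Their coefficients are then $\Delta$ and $\pm\lambda_1\lambda_2/\Delta$.

For Reidemeister III, Lemma \ref{slide} extends every upper unitriangular $3\times3$ matrix to a chain automorphism. By the Bruhat decomposition, the pairing is therefore unchanged exactly when the lower right minors $\Delta_1=q_2$ and $\Delta_2=q_2-q_1q_3$ of \eqref{R3} are nonzero. The coefficients are then multiplied by monomials in $\Delta_1,\Delta_2$, up to sign. Put $q=q_1$ and $q'=q_3$.

In both cases we continue the scan as in Proposition \ref{strata}, and obtain
\[
S=\{qq'=\chi_1-\chi_2\}\subset\A^2\times T^\circ\times\A^k .
\]
Here $T^\circ$ has as coordinates the $\Delta$'s and the parameters $r,t$ outside the window, subject to the equations of the eyes. The $\chi_i$ are units on $T^\circ$.

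The first crossing of the window is a switch on $\{q\ne0\}$ for one front, and on $\{q'\neq0\}$ for the other. These sets are strata, so $T^\circ$ is connected. The set $\{q=0\}\cap S$ is empty or is a stratum with two fewer switches and one more return. It has smaller dimension than $\{q\neq0\}\cap S$. Hence $\chi_1\neq\chi_2$ and the hypersurface $S$ is irreducible. Its closure is $Z$, and the two dense strata are $\{q\ne0\}$ and $\{q'\neq0\}$.
\end{proof}

\section{The 2-Form}

\subsection{Construction}
For families $f,g$ of degree-preserving invertible matrices, put
\[
(f|g)=\str\big(f^{-1}df\wedge dg\,g^{-1}\big),
\]
where $\str$ is the trace with signs $(-1)^\mu$. Direct expansion gives
\begin{equation}\label{cocycle}
(f|g)+(fg|h)=(f|gh)+(g|h).
\end{equation}
If $f,g\in B$, then $(f|g)$ depends only on their diagonal parts.

A \emph{standard frame} of a complex is a homogeneous basis in which it is a sum of copies of $P_1$. Standard frames exist Zariski locally on $\Aug(D)$, since the complexes are contractible. If $s$, $sh$ and $shh'$ are standard frames, then
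\begin{equation}\label{isotropic}
(h|h')=0 .
\end{equation}
Indeed, in the frame $sh$ both $h^{-1}dh$ and $dh'\,h'^{-1}$ commute with $\partial$. A chain endomorphism of a contractible complex has the form $\partial p+p\partial$. Its product with another chain endomorphism therefore has supertrace zero.

Let $e^{(k)}$ be the basis on the slice after the $k$th event, and write $e^{(k)}=e^{(k-1)}g_k$. At a cusp we first add the summand $P_{\pm1}$ to the smaller complex. Then $g_k$ is the identity at a left cusp and the splitting matrix at a right cusp.

Locally choose standard frames $s^{(k)}$ and write $e^{(k)}=s^{(k)}\varphi_k$. At a cusp, extend $\varphi$ by a constant diagonal block on $P_{\pm1}$. Define $h_k$ by $\varphi_{k-1}g_k=h_k\varphi_k$, and set
\begin{equation}\label{omega}
\omega=\sum_k\omega_k,\qquad \omega_k=(\varphi_{k-1}|g_k)-(h_k|\varphi_k).
\end{equation}
Changing $s^{(k)}$ replaces $\varphi_k$ by $h\varphi_k$. By \eqref{cocycle} and \eqref{isotropic}, this adds $(h|\varphi_k)$ to $\omega_k$ and subtracts it from $\omega_{k+1}$. Hence $\omega$ is a regular 2-form on the whole scheme $\Aug(D)$.

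\subsection{Restriction to the Strata}

\begin{prop}\label{logform}
On $S_\rho$ the form $\omega$ is the pullback of the invariant form
\begin{equation}\label{ribbon}
\sum_{\text{eyes}}\ \sum_{\alpha<\beta}j_\alpha\wedge j_\beta
\end{equation}
on $T_\rho$, where contacts are ordered along the oriented boundary of each eye. Put $\langle\,,\rangle=\frac12\omega$ on $N_\rho$. This form is nondegenerate. If $v\in H_1(\Sigma_\rho)$, then $\langle v,\cdot\rangle$ is intersection with $v$, and it is a primitive character when $v$ is primitive.
\end{prop}
\begin{proof}
Use the frames $f\tau^{-1}$ from Proposition \ref{strata}, so that $\varphi_k=\tau u\in B$ on each slice. We claim that each contact of weight $z$ contributes $\sigma\dlog\tau\wedge\dlog z$, where $\tau$ is the entry on its path just before the contact, and that nothing else contributes.

At a marked point we have $h_k=1$, and the claim is immediate. At all other events $(\varphi_{k-1}|g_k)=0$, since $g_k$ is an element of $U$ times a constant permutation. It remains to compute $(h_k|\varphi_k)$.

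At a left cusp, a departure or a crossing of nonzero degree, $h_k$ is constant. At a return, $h_k=h^\circ w$ with $h^\circ=\tau x(r)p\tau^{-1}\in U$, and $w\varphi_kw^{-1}\in B$. So the term vanishes. At a right cusp, $h_k\in B$ has diagonal entries $1$ on the surviving strands, while $\varphi_k$ is constant on the other two. The term vanishes again.

At a switch, \eqref{gauss} gives $h_k=\tau y(r^{-1})p\tau^{-1}$. On the strands $i,i+1$ the blocks of $h_k$ and $\varphi_k$ are
\[
y(\eta),\quad \eta=\frac{\tau_i}{r\tau_{i+1}},\qquad\text{and}\qquad
\begin{pmatrix}-\tau_i/r&0\\ \tau_{i+1}&r\tau_{i+1}\end{pmatrix}.
\]
The factor $p\in U$ does not contribute. The $(i+1,i)$ entry of $d\varphi_k\,\varphi_k^{-1}$ is $\eta^{-1}\dlog r$. Therefore
\[
\omega_k=-\sigma\dlog\eta\wedge\dlog r
=\sigma\dlog\tau_i\wedge\dlog r^{-1}+\sigma\dlog\tau_{i+1}\wedge\dlog r,
\]
which proves the claim.

Summing along a path gives $\sum_{\alpha<\beta}j_\alpha\wedge j_\beta$ in the order of its orientation. The terms with $\alpha,\beta$ on opposite paths of an eye add up to zero, because the total flow out of the eye is zero. This proves \eqref{ribbon}.

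When one of two flows is closed, half of \eqref{ribbon} is the usual formula for their intersection number on a ribbon graph. We fix the sign of the intersection form accordingly. There is one marked point on each boundary circle. So $N_\rho\to H_1(\Sigma_\rho,\partial\Sigma_\rho)$ is onto, and its kernel is spanned by boundary circles. By Lefschetz duality, a primitive class in $H_1(\Sigma_\rho)$ gives a primitive character. Finally, suppose $v$ is in the kernel of $\langle\,,\rangle$. It is orthogonal to $H_1(\Sigma_\rho)$, so it is a combination of boundary circles and hence closed. Then duality gives $v=0$.
\end{proof}

\subsection{The Rank of the Form}
A front is a \emph{plat} if all its left cusps come first, all its right cusps come last, and no cusps are nested. Every front can be moved to a plat. For a plat we treat the right cusps as a single last event, whose matrix in $U$ is the product of the splitting matrices. The proof of Proposition \ref{logform} is unchanged.

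\begin{prop}\label{rank}
For a plat $D$, the rank of $\omega$ is locally constant on the smooth locus of the scheme $\Aug(D)$.
\end{prop}
\begin{proof}
Let slice $0$ follow the left cusps, and let $V$ be its complex. Number the remaining events $1,\dots,l$, the last one being the right cusps. Taking $\varphi_k=g_1\cdots g_k$ for $k<l$ in \eqref{omega} gives
\[
\omega=\sum_{k=1}^l(g_1\cdots g_{k-1}|g_k).
\]

\emph{Step 1: tangent vectors.} Fix a point $\varepsilon$, and regard each $e^{(k)}$ as a basis of $V$. Let $\fg^i$ be the space of endomorphisms of $V$ of degree $-i$. With $\delta=[\partial,\cdot\,]$ this is an acyclic complex. Put $\fh=\ker(\delta|\fg^0)=\delta\fg^{-1}$. Let $\fb_k\supset\fn_k$ be the triangular and strictly triangular endomorphisms for $e^{(k)}$. Under $(a,a')\mapsto\str(aa')$ we have $\fn_k^\perp=\fb_k$, and $\fh$ is isotropic.

A first order deformation of $g_1\cdots g_k$ has logarithmic derivative $a_k\in\fg^0$, with $a_0=0$. The difference $\gamma_k=a_k-a_{k-1}$ lies in the following space $\Gamma_k$.
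\begin{itemize}
\item At a crossing of degree zero, $\Gamma_k$ is spanned by the elementary map $e_i\mapsto e_{i+1}$ in the basis $e^{(k-1)}$. At other crossings, $\Gamma_k=0$.
\item At a marked point, $\Gamma_k$ is spanned by the projection onto its generator.
\item At the last event, $\Gamma_l=\fn_{l-1}^0$.
\end{itemize}
The linearized equations are
\begin{equation}\label{linear}
\delta a_k\in\fn_k\quad(k<l),\qquad \delta a_l=0 .
\end{equation}
The tangent space consists of the tuples $(\gamma_k)_{k<l}$ for which some $\gamma_l$ solves \eqref{linear}. For two solutions, summation by parts and $\str(a_la'_l)=0$ give
\[
\omega(\gamma,\gamma')=\sum_k\str(a_{k-1}\gamma_k'-a'_{k-1}\gamma_k)
=\sum_k\str\big((a_{k-1}+a_k)\gamma'_k\big).
\]
This does not depend on the choice of $\gamma_l$. Indeed, two choices differ by an element of $\fh\cap\fn_{l-1}$, which is orthogonal to $a'_{l-1}=a'_l-\gamma'_l$.

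\emph{Step 2: multipliers.} A vector $\gamma$ is in the kernel of $\omega$ exactly when the last expression, as a functional of $\gamma'$, is a combination of the equations \eqref{linear}. Such a combination is $\sum_k\str(\delta p_k\cdot a'_k)$, with $p_k\in\fn_k^{-1}$ for $k<l$ and $p_l\in\fg^{-1}$. Put $q_k=\sum_{j\ge k}\delta p_j\in\fh$. The condition becomes
\begin{equation}\label{kernel}
a_{k-1}+a_k-q_k\ \perp\ \Gamma_k\qquad(1\le k\le l).
\end{equation}
Put $z_k=2a_k-q_{k+1}$ for $0\le k<l$. Then the left side of \eqref{kernel} is $z_{k-1}+\gamma_k$, and
\begin{equation}\label{recursion}
z_0=-q_1,\qquad z_k=z_{k-1}+2\gamma_k+\delta p_k,\qquad \delta p_k\in\fn_k .
\end{equation}

We claim that \eqref{kernel} holds if and only if $z_k\in\fn_k$ for all $k$. If $z_k\in\fn_k$ for all $k$, then $\gamma_k=0$ at marked points by \eqref{recursion}. So $z_{k-1}+\gamma_k\in\fn_{k-1}$, which gives \eqref{kernel}.

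Conversely, assume \eqref{kernel}. For $k=l$ it gives $z_{l-1}\in\fb_{l-1}$. We proceed backwards. Suppose $z_k\in\fb_k$, and put $z=z_k-\delta p_k\in\fb_k$. At a crossing of degree zero, \eqref{kernel} says that $z$ also preserves the flag of $e^{(k-1)}$. Hence $z_{k-1}=z-2\gamma_k\in\fb_{k-1}$, and the diagonal entries follow the strands through the crossing. The same conclusion is immediate at the other crossings. At a marked point, $z_{k-1}\in\fb_{k-1}$, and \eqref{kernel} says that the diagonal entries on its two sides have sum zero.

The elements $z_0$ and $z_{l-1}+2\gamma_l=2a_l-q_l$ commute with $\partial$. So the diagonal entries agree on the two branches of every cusp. They are therefore constant on each component of $\Lambda$ minus its marked point, which is an interval. The condition at the marked point forces this constant to be zero. The claim follows.

\emph{Step 3: semicontinuity.} Choose any $q_1\in\fh\cap\fn_0$ and any $p_k\in\fn_k^{-1}$ for $1\le k<l$. There are unique $\gamma_k\in\Gamma_k$, for $k<l$, such that \eqref{recursion} gives $z_k\in\fn_k$. Put $\gamma_l=-z_{l-1}/2$ and $q_{k+1}=q_k-\delta p_k$. Then $2a_k=q_{k+1}+z_k$ for $k<l$ and $2a_l=q_l$, so \eqref{linear} holds. By Step 2, the resulting vectors are exactly the kernel of $\omega$.

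In the bases $e^{(k)}$, this describes the kernel as the image of a fixed vector space under a linear map that depends regularly on $\varepsilon$. Its dimension is thus lower semicontinuous. On the smooth locus it is also upper semicontinuous, being the kernel of a form on a vector bundle.
\end{proof}

\section{Cluster Structures on Augmentation Varieties}

\subsection{The Seed of a Component}
Fix a component $Z$ with dense ruling $\rho$. Write $T=T_\rho$, $K=K(Z)$ and $n=\dim T$. By Proposition \ref{logform}, the form $\omega^{n/2}$ is a nonzero multiple of the invariant volume form $\Omega$ of $T$. For a divisorial valuation $\nu$ of $K$, put $a(\nu)=1+\ord_\nu\Omega$. We call $\nu$ \emph{crepant} if $a(\nu)=1$.

Let $F$ be a prime divisor on a smooth variety $Y$ birational to $Z$. The restriction of $\ord_F$ to $K$ is trivial or equals $e\nu$, with $e\geq1$ and $\nu$ divisorial \cite[Lemma 4.1]{BHJ}. In the second case we say that $F$ \emph{lies over} $\nu$. Along $F$ we then have
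\begin{equation}\label{order}
\ord_F\Omega=e\,a(\nu)\ \text{ in }\Omega^n_Y(\log F),\qquad
\ord_F\Omega=e\,a(\nu)-1\ \text{ in }\Omega^n_Y .
\end{equation}
To see this, write $\Omega$ as a unit times $z_1^{a(\nu)}\dlog z_1\wedge dz_2\wedge\dots\wedge dz_n$, where $z_1=0$ is the divisor of $\nu$. The function $z_1$ vanishes to order $e$ on $F$, and $dz_2\wedge\dots\wedge dz_n$ restricts to a nonzero form on $F$.

\begin{defn}
Let $\cD(Z)$ be the set of crepant valuations $\nu$ of $K$ such that some divisor $F$ lying over $\nu$ has a center on $Z$.
\end{defn}

All prime divisors of $T$ belong to $\cD(Z)$, because $S_\rho$ is open in $Z$. The set is unchanged if $Z$ is multiplied by an affine space. In the next statement, $y_v$ is the character $\langle v,\cdot\rangle$ and $E(v,c,r)$ is the valuation defined in Appendix \ref{app}.

\begin{prop}\label{finite}
The set $\cD(Z)$ consists of the prime divisors of $T$ and finitely many valuations $E(v,c,r)$, with $v\in H_1(\Sigma_\rho)$ primitive, $c\in\C^\times$ and $r\geq1$.
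\end{prop}
\begin{proof}
Let $F$ be any divisor with a center on $Z$. Its orders on characters define $w_F\in N_\rho$. The values $t$ of the marked points are units on $Z$, so $w_F\in H_1(\Sigma_\rho)$. Suppose $w_F$ is a positive multiple of a primitive vector $v$. The residue of $\omega$ along $F$ is a nonzero multiple of $\dlog(y_v|_F)$. But $\omega$ is regular on $\Aug(D)$, and hence along $F$. Therefore
\begin{equation}\label{constant}
y_v\text{ is constant on }F .
\end{equation}
By Lemma \ref{recognize}, every $\nu\in\cD(Z)$ is a divisor of $T$ or has the stated form.

We next bound $v$ and $r$. Choose a smooth projective toric compactification $\overline T$. Choose a resolution $Y\to Z$ on which $Y\to\overline T$ is a morphism and the preimage of the boundary is a simple normal crossings divisor $G=\bigcup G_i$. The form $\Omega$ is a section of $\Omega^n_Y(\log G)$. It is also regular on $Y$. Each $G_i$ restricts nontrivially to $K$, so \eqref{order} shows that $\Omega$ vanishes along $G_i$ as a logarithmic form. Thus $\Omega$ is a section of $\Omega_Y^n(\log G)(-G)$.

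Let $F$ lie over $\nu=E(v,c,r)\in\cD(Z)$ and have a center on $Z$. Put $m_i=\ord_F(G_i)\ge0$. Logarithmic forms pull back to logarithmic forms, so \eqref{order} gives $e\geq\sum m_i$. Moreover,
\[
e\,rv=w_F=\sum_i m_i\,w_{G_i}.
\]
Hence $rv$ is a lattice point in the convex hull of $0$ and the $w_{G_i}$. There are finitely many such points.

To bound $c$, choose $\overline T$ so that each of these finitely many $v$ spans a ray of its fan, and choose $Y$ accordingly. The center of $F$ on $Y$ maps into the open orbit of the toric divisor of $v$, where $y_v$ is regular. It lies on some $G_i$. This $G_i$ maps into the same toric divisor and meets its open orbit, so $w_{G_i}$ is a positive multiple of $v$. By \eqref{constant}, $y_v$ is constant on $G_i$, and its value there must be $c$. There are finitely many $G_i$.
\end{proof}

\begin{defn}
The seed $\s(Z)$ on $T_\rho$ contains the pair $(v,c)$ with multiplicity equal to the largest $r\geq0$ such that $E(v,c,r)\in\cD(Z)$.
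\end{defn}

Its exchange matrix consists of the intersection numbers of the classes $v$, by Proposition \ref{logform}.

\begin{thm}\label{laurent}
We have $\cU(Z)=\{f\in K:\nu(f)\ge0\text{ for all }\nu\in\cD(Z)\}$. In particular, $\cO(Z)\cap K\subset\cU(Z)$.
\end{thm}
\begin{proof}
The set $\Val(\s(Z))$ is obtained from $\cD(Z)$ by adding $E(v,c,r')$ whenever $0<r'<r$ and $E(v,c,r)\in\cD(Z)$. By Lemma \ref{val}, these valuations impose no further conditions. A regular function on $Z$ has nonnegative order along every divisor with a center on $Z$.
\end{proof}

\begin{thm}\label{invariance}
Under the isomorphisms of Proposition \ref{moves}, corresponding components $Z,Z'$ have the same cluster charts. Their quivers are mutation equivalent, up to reversing the arrows in some connected components.
\end{thm}
\begin{proof}
By Proposition \ref{flip}, the two components have the same field $K$ and the same form $\Omega$ up to sign. Hence $\cD(Z)=\cD(Z')$. All divisors of $T_{\rho'}$ lie in this set. So Lemma \ref{elementary} shows that $T_{\rho'}$ is a cluster chart of $\s(Z)$. Let $\s'$ be the resulting seed on it.

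At a valuation $E(v,c,r)$, the only primitive characters with constant residue are $y_v^{\pm1}$. Thus the valuations $E(v,c,r')$ for $0\le r'\le r$ are determined by the torus and $E(v,c,r)$, without reference to the skew form. Since $\Val(\s')\supset\cD(Z')$, it follows that
\[
\Val(\s(Z'))\subset\Val(\s')=\Val(\s(Z)).
\]
By symmetry these sets are equal. Lemma \ref{elementary} now shows inductively that each cluster chart of one seed is a cluster chart of the other.

The seeds $\s'$ and $\s(Z')$ have the same vectors $v_i$, and the same characters $y_{v_i}$ up to inversion. Their exchange matrices therefore agree up to the signs of the rows. Both are skew-symmetric, so these signs are constant on each connected component of the quiver.
\end{proof}

\subsection{Smooth Components}

\begin{thm}\label{smooth}
Suppose the scheme $\Aug(D)$ is smooth along $Z$. Then $\cO(Z)\cap K=\cU(Z)$.

If also $\rho$ has no returns, then $Z=\Spec\cU(Z)$ and $\Val(\s(Z))$ is the set of prime divisors of $Z$. The cluster charts are open in $Z$ and cover it up to codimension two. The seed has one vertex for each stratum of codimension one.
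\end{thm}
\begin{proof}
We claim that each prime divisor $F$ of $Z$ either restricts trivially to $K$ or lies over a crepant valuation. The claim and the smoothness hypothesis are preserved by moves, so we may assume that $D$ is a plat. By Propositions \ref{logform} and \ref{rank}, $\omega$ has rank $n$ at every point of $Z$. So $\Omega$ is a nowhere vanishing $n$-form on $Z$. Then \eqref{order} gives $e\,a(\nu)=1$, which proves the claim.

By Theorem \ref{laurent}, an element of $\cU(Z)$ has no pole on any divisor of $Z$. Since $Z$ is normal, it is regular. This proves the first statement.

Now return to the given front and suppose that $\rho$ has no returns. Then $K=\C(Z)$ and $\cO(Z)=\cU(Z)$. By the claim, $\Omega$ is a nowhere vanishing volume form on $Z$. For a cluster chart $T'$, the inclusion $\cU(Z)\subset\cO(T')$ gives a birational morphism $T'\to Z$. It preserves volume forms, so it is \'etale, and hence an open embedding.

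Every element of $\Val(\s(Z))$ is a divisor of some cluster chart, and thus of $Z$. Conversely, every divisor of $Z$ lies in $\cD(Z)\subset\Val(\s(Z))$, and so meets a cluster chart. Finally, the number of vertices is the number of elements of $\Val(\s(Z))$ that are not divisors of $T$. These are the closures of the strata of codimension one.
\end{proof}

\subsection{Positive Links}

\begin{thm}\label{positive}
Let $D$ be a positive front and let $m=2$. Then $\Aug(D)$ is smooth and irreducible. Its coordinate ring is an upper cluster algebra of geometric type and full rank, with invertible frozen variables. The vectors of its seed are the Hopf cycles. Each is oriented so that the parameter $r$ of its left crossing has degree one.
\end{thm}
\begin{proof}
All crossings have degree zero, so the conditions at crossings are vacuous. Let $l$ be the number of crossings. Temporarily place one marked point just before each right cusp, which multiplies $\Aug(D)$ by a torus. The equation at a cusp then says that a coefficient is nonzero, and it determines $t$. We obtain an open subset of $\A^l$. Hence $Z=\Aug(D)$ is smooth, irreducible and factorial. The codimension of a stratum is its number of departures. So $\rho_0$ is dense, it has no returns, and Theorem \ref{smooth} applies.

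\emph{The cluster variables.} Let $F_i$ be the components of $Z\setminus T$, and let $A_i$ generate the ideal of $F_i$. Together with a basis of $\cO(Z)^\times/\C^\times$, the $A_i$ form a basis of characters of $T$, up to scalars. The cocharacters $v_i$ of the $F_i$ are part of the dual basis. In particular they are primitive and independent.

The characters $y_{v_i}$ are also independent, since the skew form is nondegenerate. Rescaling the variables, we may assume that all $c_i=-1$. Mutation at $i$ replaces $A_i$ by $(1+y_{v_i})/A_i$, up to a monomial in the other variables. This is the exchange relation of a seed of geometric type and full rank. The ring $\cO(Z)$ is the intersection of the Laurent rings of this seed and its neighbors. In full rank, that intersection is the upper cluster algebra \cite[Corollaries 1.7 and 1.9]{BFZ}.

\emph{The rulings of codimension one.} Let $\rho_1$ have a single departure, at a crossing $k$. It agrees with $\rho_0$ to the left of $k$. Let $X,X'$ be the eyes of $\rho_0$ that meet at $k$. After $k$, their four strands are paired in the interlaced way.

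The eyes of $\rho_0$ never cross, and $X,X'$ are adjacent at $k$. So on every later slice where both exist, any third eye encloses all four of their strands or none. It is not interlaced with either new pair. Hence all crossings of $\rho_1$ are switches until the next crossing $k'$ between $X$ and $X'$. That crossing is a return, and it restores $\rho_0$. If there is no such $k'$, the pairing fails at a right cusp of $X$ or $X'$. Thus the divisors $F_i$ correspond to the Hopf cycles.

\emph{Their cocharacters.} Let $F$ be the divisor of $\rho_1$, and let $j\neq k,k'$ be a crossing. On both sides of $j$, one of the two pairs at $j$ is common to $\rho_0$ and $\rho_1$, and it encloses only complete pairs in both rulings. Over the local ring of $F$, the enclosed strands span an acyclic subquotient. The coefficient of the pair is obtained by cancelling this subquotient. So it is regular along $F$, and it specializes to the nonzero coefficient for $\rho_1$.

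The switch parameter $r_j$ is a ratio of two such coefficients, up to sign. It is therefore a unit along $F$. So the cocharacter of $F$ is a flow supported on the bands $k$ and $k'$. It is primitive, and $r_k$ vanishes on $F$. Hence it is the Hopf cycle with the stated orientation.
\end{proof}

\section{From Fillings to Clusters}\label{fillings}

We describe the map of a decomposable cobordism one piece at a time. These are the Morse complex versions of the maps of \cite{EHK}; compare \cite{PR} for coefficients in $\Z/2$. We take them as the definition.

\medskip\noindent\textbf{(I) Isotopy.} We use the isomorphisms of Proposition \ref{moves}.

\medskip\noindent\textbf{(II) Birth.} A small unknot has a single augmentation, with $t=-1$. Adding it changes neither $\Aug(D)$ nor its strata.

\medskip\noindent\textbf{(III) Saddle.} The front $D_+$ has adjacent strands $i,i+1$ with $\mu(i)=\mu(i+1)+1$. In $D_-$ they are replaced by a right cusp followed by a left cusp. Let $O\subset\Aug(D_+)$ be the open subscheme on which $\lambda=[\partial e_i:e_{i+1}]$ is invertible. It is the union of the strata in which these two strands are paired.

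Keep the marked points of $D_+$, and add two more, $t$ and $t'$, on the upper branches of the two new cusps. By \eqref{split} and Lemma \ref{push}, the assignments $t=-\lambda^{-1}$ and $t'=\lambda$ identify $O$ with the locus $tt'=-1$ in the augmentation scheme of $D_-$ with all these marked points.

If $D_-$ has one more component than $D_+$, there is one extra marked point, and the equation determines its value. If $D_-$ has one fewer component, there are three extra marked points, and the equation determines one of them. Thus
\begin{equation}\label{saddle}
O\cong\Aug(D_-)\qquad\text{or}\qquad O\cong\Aug(D_-)\times\Gm^2,
\end{equation}
compatibly with the strata.

\medskip
Composing these maps, a decomposable cobordism $L$ gives an open embedding
\[
\Phi_L:\Aug(D_-)\times\Gm^{d}\times\A^a\hookrightarrow\Aug(D_+)\times\A^{a'},
\]
where $d=|\pi_0\Lambda_+|-|\pi_0\Lambda_-|-\chi(L)$. It sends each component $Z_-$ onto a dense subset of a component $Z_+$. For a filling, $\Aug(D_-)$ is a point, and we call $T_L=\Gm^d$ the \emph{chart of $L$}.

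\begin{thm}\label{cobordism}
The map $\Phi_L$ identifies $K(Z_+)$ with the function field of $T\times\Gm^d$, for any cluster chart $T$ of $Z_-$. The torus $T\times\Gm^d$ is a cluster chart of $Z_+$. In particular, the chart of a decomposable filling is a cluster chart.
\end{thm}
\begin{proof}
Isotopies are covered by Theorem \ref{invariance}, and births change nothing. For a saddle, \eqref{saddle} shows that the dense rulings satisfy $T_{\rho_+}=T_{\rho_-}\times\Gm^d$.

Extend each valuation of $K(Z_-)$ by multiplying its divisor by $\Gm^d$. This preserves crepancy. It also preserves the existence of a center, because $Z_-\times\Gm^d$ is open in $Z_+$. So $\cD(Z_-)$ extends into $\cD(Z_+)$. As in the proof of Theorem \ref{invariance}, the valuations $E(v,c,r')$ with $r'\le r$ are determined by $E(v,c,r)$ and the torus. Hence $\Val(\s(Z_-))$ extends into $\Val(\s(Z_+))$.

Now induct on the number of mutations from $T_{\rho_-}$ to $T$. At each step, all divisors of the new torus times $\Gm^d$ lie in $\Val(\s(Z_+))$. Lemma \ref{elementary} shows that this product is a cluster chart.
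\end{proof}

\appendix
\section{Cluster Varieties}\label{app}

We use the description of cluster varieties by vectors in a lattice with a skew form \cite{FG,GHK}. The vectors may be linearly dependent, and the coefficients are complex numbers. Lemma \ref{val} is a form of the mutation invariance in \cite[\S3]{GHK}. We include its proof because we allow repeated vectors.

Let $T$ be a torus with cocharacter lattice $N$, characters $x^m$, invariant volume form $\Omega$, and a nondegenerate rational skew form on $N$. A vector $v\in N$ is \emph{admissible} if it is primitive and $\langle v,\cdot\rangle$ is a primitive integral functional. Write $y_v$ for this character.

\begin{defn}
A \emph{seed} $\s$ on $T$ is a finite family of pairs $(v_i,c_i)$, with $v_i$ admissible and $c_i\in\C^\times$. Its quiver has exchange matrix $\langle v_i,v_j\rangle$. The \emph{mutation} at $i$ is the seed on the torus with characters
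\[
x'^m=x^m(1-y_{v_i}/c_i)^{-m(v_i)}
\]
given by $(v_i',c_i')=(-v_i,c_i^{-1})$ and, for $j\neq i$, by
\[
v_j'=v_j+[\langle v_j,v_i\rangle]_+v_i,\qquad c'_j=c_j(-c_i)^{[\langle v_j,v_i\rangle]_+}.
\]
Here $[a]_+=\max(a,0)$. The tori reached by sequences of mutations are the \emph{cluster charts}. Two charts are equal if they have the same coordinate ring in $\C(T)$. The intersection of these rings is the \emph{upper cluster algebra} $\cU(\s)$.
\end{defn}

The functions $-y_{v_i}/c_i$ obey the usual mutation rule for cluster Poisson coordinates. Mutations preserve $\Omega$.

For admissible $v$, $c\in\C^\times$ and $r\in\Z$, let $E(v,c,r)$ be the valuation of the divisor $\{y_v=c\}$ in the torus with characters $x^m(1-y_v/c)^{-rm(v)}$. It is crepant, meaning that $\Omega$ has order zero along it. It takes the value $rm(v)$ on $x^m$. Also $E(-v,c^{-1},r)=E(v,c,-r)$.

\begin{lem}\label{recognize}
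Let $\nu$ be a crepant divisorial valuation of $\C(T)$. If $\nu$ vanishes on all characters, it is a divisor of $T$. Suppose instead that $\nu(x^m)=rm(v)$, with $r>0$ and $v$ admissible, and that $y_v$ has constant residue $c$ at $\nu$. Then $\nu=E(v,c,r)$.
\end{lem}
\begin{proof}
In the first case $\nu$ has a center on the smooth variety $T$. The form $\Omega$ vanishes on every exceptional divisor over $T$, so $\nu$ is a divisor of $T$.

In the second case, choose a basis of characters $x,y_v,z_3,\dots,z_n$ such that $x$ has degree one on $v$ and the others have degree zero. Then
\[
\Omega=\pm\frac{y_v-c}{y_v}\,\dlog x\wedge\dlog(y_v-c)\wedge\dlog z_3\wedge\dots\wedge\dlog z_n .
\]
A wedge of logarithmic differentials has at most a simple pole. So crepancy forces $\nu(y_v-c)=1$. Hence $\nu$ vanishes on the characters $x^m(1-y_v/c)^{-rm(v)}$. By the first case, it is the divisor $\{y_v=c\}$ of their torus.
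\end{proof}

Let $n(v,c)$ be the multiplicity of $(v,c)$ in $\s$. Define $\Val(\s)$ to consist of the prime divisors of $T$ and the valuations $E(v,c,r)$ with $1\le r\le n(v,c)$.

\begin{lem}\label{val}
The set $\Val(\s)$ is invariant under mutation. It is the set of all prime divisors of all cluster charts, and
\[
\cU(\s)=\{f:\nu(f)\ge0\text{ for all }\nu\in\Val(\s)\}.
\]
If $f\in\cO(T)$ is regular at $E(v,c,r)$, then it is regular at $E(v,c,r')$ for $0\le r'\le r$.
\end{lem}
\begin{proof}
Mutate at $(v,c)$, and let primes refer to the new torus. The two tori have the same divisors away from $\{y_v=c\}$. We have $E(v,c,r)=E'(v,c,r-1)$ for all $r\in\Z$. This matches the change of $n(v,c)$ by $-1$ and of $n(-v,c^{-1})$ by $+1$.

Let $\nu=E(v_j,c_j,r)$ with $r>0$, where $(v_j,c_j)$ is neither $(v,c)$ nor $(-v,c^{-1})$. Put $b=\langle v_j,v\rangle$. Then $\nu(1-y_v/c)=-r[b]_+$, so $\nu(x'^m)=rm(v_j')$. Moreover,
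\[
y'_{v_j'}=y_{v_j}\,y_v^{[b]_+}(1-y_v/c)^{-b}
\]
has residue $c_j'$ at $\nu$. By Lemma \ref{recognize}, $\nu=E'(v_j',c_j',r)$. This proves invariance.

The valuation $E(v,c,r)$ becomes a divisor of the torus after $r$ mutations at copies of $(v,c)$. This gives the two descriptions. For the last statement, write $f=\sum_k f_kx^k$, where $x$ has degree one on $v$ and the $f_k$ have degree zero. The value of $E(v,c,r)$ on $f$ is $\min_k(kr+\ord_{y_v=c}f_k)$, which is concave in $r$.
\end{proof}

\begin{lem}\label{elementary}
Let $T=(\Gm)_q\times T^\circ$ be a cluster chart of $\s$. Let $T'=(\Gm)_{q'}\times T^\circ$, where $qq'$ is a nonzero difference of two units on $T^\circ$. If all divisors of $T'$ lie in $\Val(\s)$, then $T'$ is a cluster chart.
\end{lem}
\begin{proof}
Up to a unit, $qq'=\prod_k(y-d_k)$ for a primitive character $y$ of $T^\circ$ and distinct constants $d_k$. The product may be empty. Let $v$ be the cocharacter of the first factor of $T$.

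The divisor $\{y=d_k\}$ of $T'$ takes the value $m(v)$ on $x^m$. It lies in $\Val(\s)$, so it equals $E(v,c_k,1)$ for a pair $(v,c_k)$ of the seed on $T$. The primitive character $y_v$ is constant on this divisor. Hence $y_v=y^{\pm1}$ and $c_k=d_k^{\pm1}$. Mutating once at each $(v,c_k)$ gives $T'$.
\end{proof}

\end{document}
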